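\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\Pen}{\mathrm{Pen}}
\DeclareMathOperator{\Var}{Var}
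\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Finite-size correction to the Parisi formula]{The finite-size correction to the Parisi formula for the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free energy of the Sherrington--Kirkpatrick model with $N$ spins and no external field differs from its limit by $N^{-4/5+o(1)}$, at every positive temperature below the critical one. The correction is therefore smaller than the often predicted $N^{-2/3}$, and larger than the sample-to-sample fluctuations. Both bounds rest on a second-order cavity equation along Guerra's interpolation. For the upper bound, we use it to show that a very small penalty makes the optimal order parameter effectively atomic. For the lower bound, we use it to show that the overlap reacts to small perturbations of the order parameter, and hence must fluctuate.
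\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Fix $\beta>1$, and let $g=(g_{ij})$ be independent standard Gaussian variables. For $N\ge1$, the Hamiltonian and the partition function of the Sherrington--Kirkpatrick (SK) model are
\[
H_N(\sigma):=\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^N g_{ij}\sigma_i\sigma_j,
\qquad
Z_N:=2^{-N}\sum_{\sigma\in\{-1,1\}^N}e^{H_N(\sigma)}.
\]
Given a probability measure $\mu$ on $[0,1]$, we write $x_\mu(q):=\mu([0,q])$, we let $\Phi_\mu$ solve
\[
-\partial_q\Phi_\mu=\frac{\beta^2}{2}\left(\partial_y^2\Phi_\mu+x_\mu(q)(\partial_y\Phi_\mu)^2\right),
\qquad \Phi_\mu(1,y)=\log\cosh y,
\]
and we set
\[
\cP(\mu):=\Phi_\mu(0,0)-\frac{\beta^2}{2}\int_0^1 q\,x_\mu(q)\,\d q,
\qquad \sP:=\min_\mu\cP(\mu).
\]
By the Parisi formula \cite{gue03,Tpaper}, the quantity $N^{-1}\E\log Z_N$ converges to $\sP$ from below. We determine the exponent of this convergence.

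\begin{theorem}[Finite-size correction]\label{t.main}
For every $\beta>1$, we have, as $N$ tends to infinity,
\[
\sP-\frac1N\E\log Z_N=N^{-4/5+o(1)}.
\]
\end{theorem}

The same correction is seen on a typical sample.

\begin{theorem}[Typical samples]\label{t.typical}
For every $\beta>1$ and $\eta>0$, we have
\[
\lim_{N\to\infty}\P\left[N^{1/5-\eta}\le N\sP-\log Z_N\le N^{1/5+\eta}\right]=1.
\]
Moreover, $\P[\log Z_N\ge N\sP]\le\exp(-N^{1/25-\eta})$ for every sufficiently large $N$.
\end{theorem}

The proofs go through the fractional moments
\[
p_N(\theta):=\frac1\theta\log\E\left[Z_N^\theta\right],
\]
with $\theta$ close to $N^{-4/25}$. Guerra's interpolation, recalled in Section~\ref{s.interp}, expresses $N\cP(\mu)-p_N(\theta)$ as an integral of squared overlap deviations. The exponent comes from a competition between two costs. Replacing the minimizer of $\cP$ by a measure with $k$ atoms raises $N\cP$ by about $Nk^{-4}$, while each atom contributes about one unit to Guerra's remainder. The two costs balance when $k=N^{1/5}$.

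In Section~\ref{s.conc}, we derive concentration estimates for the overlap from the Brascamp--Lieb inequality. They give the expected cost per atom, provided that $\mu$ satisfies a second-order optimality condition at finite $N$. For a measure with a density, they only bound the remainder by $N^{1/3}$. The main new ingredient is Proposition~\ref{p.cavity}, which is proved in Section~\ref{s.cavity}. It is a cavity equation for the mean overlap. The usual error in such an equation is the variance of the overlap. We show that, apart from one explicit term and one term of small total variation, the error is only of the size of the third moment.

In Section~\ref{s.upper}, we prove the upper bound in Theorem~\ref{t.main}. At each time of the interpolation, we minimize over $\mu$ after adding a penalty of size about $N^{1/5}$ that favors atoms. The cavity equation then forces the minimizer to behave like a measure with $N^{1/5}$ atoms. In Section~\ref{s.lower}, we prove the lower bound and Theorem~\ref{t.typical}. There, we perturb $\mu$ randomly on scale $N^{-1/5}$. The cavity equation says that the mean overlap compensates for the perturbation, and a response of this size requires a variance that is incompatible with a smaller correction.

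We next discuss earlier work. The limit of $N^{-1}p_N(\theta)$ for fixed $\theta$ was identified in \cite{talagrand2007large,conmin,CGKLM}. Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat \cite{CGKLM} use it to obtain the upper large deviations of the ground-state energy. They point to three questions raised in the physics literature: the behavior of the rate function near its minimum, the size of the fluctuations, and the rate of convergence of the mean. For the first question, the exponent $6/5$ was established by Aronow and Lopatto \cite{AL}, and the constant at positive temperature by Pei \cite{Pei}. For the second, the preprints \cite{OAI1,OAI2} show that $\log Z_N$ fluctuates on scale $N^{1/6}$ when $\beta>1$. Theorem~\ref{t.main} answers the third question at positive temperature.

The best previous bounds that we know of are those of \cite[Theorem~1.4]{AL}, which place the correction between $cN^{-11/12}$ and $CN^{-2/3}$. The exponent $2/3$ had been proposed for the free energy on the basis of simulations \cite{billoire}, and for the internal energy in \cite{aspelmeier}. On the other hand, Parisi, Sarra and Talamanca \cite{PST} obtained an exponent close to $0.8$ from a non-rigorous computation restricted to longitudinal fluctuations, and Theorem~\ref{t.main} confirms this value. The relation between finite-size corrections and the locking of overlaps under a weak coupling is studied in \cite{FPR}.

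Several ideas below come from \cite{AL}: minimizing over $\mu$ along the interpolation, the comparison \eqref{e.HC}, the Brascamp--Lieb estimate \eqref{e.BL}, and the passage from $p_N(\theta)$ to $\E\log Z_N$ through the convexity theorem of \cite{chenconvex}. The cavity interpolation is Talagrand's \cite{Tbook}.

Our arguments use facts about the one-dimensional Parisi equation from the preprints \cite{Lopatto,Pei}. These are collected in Proposition~\ref{p.inputs}. Our estimates are not uniform in $\beta$, so the corresponding exponent for the ground-state energy is not determined here. We also do not know whether the factor $N^{o(1)}$ can be removed.

\subsection*{Notation}
Constants $c,C\in(0,\infty)$ depend only on $\beta$. We write $A\prec B$, or $B\succ A$, if $A\le N^{o(1)}B$ uniformly in all the variables under consideration. We denote by $|J|$ the Lebesgue measure of a set $J$, and by $\osc_Jf$ the oscillation of a function $f$ over $J$.

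\section{The Parisi equation and Guerra's interpolation}\label{s.interp}

\subsection{A single spin}
The function $\Phi_\mu(q,\cdot)$ is even and satisfies $0<\partial_y^2\Phi_\mu\le1$. Its derivatives in $y$ of any positive order are bounded uniformly in $\mu$, and depend continuously on $\mu$ \cite{ACprop}. Let $Y$ solve $\d Y_q=\beta^2x_\mu(q)\partial_y\Phi_\mu(q,Y_q)\,\d q+\beta\,\d B_q$ with $Y_0=0$, and write $\Phi_j:=\partial_y^j\Phi_\mu(q,Y_q)$. We define
\[
\Xi_\mu(q):=\E[\Phi_1^2]-q,\qquad
\sa_\mu(q):=\beta^4\E[\Phi_3^2],\qquad
\sfb_\mu(q):=2\beta^4\E[\Phi_2^3].
\]
By compactness, $c\le\sfb_\mu\le C$. By It\^o's formula, $\Xi_\mu'$ is Lipschitz, and each of $\sa_\mu'$ and $\sfb_\mu'$ is of the form $f_0+x_\mu f_1$, where $f_0$ and $f_1$ are bounded and Lipschitz uniformly in $\mu$. Moreover,
\begin{equation}\label{e.Xi}
\Xi_\mu''=\sa_\mu-x_\mu\sfb_\mu,
\qquad
\d\Xi_\mu''=\sA_\mu\,\d q-\sfb_\mu\,\d\mu,
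\end{equation}
where $\sA_\mu:=\sa_\mu'-x_\mu\sfb_\mu'=\beta^6\E[\Phi_4^2-12x_\mu\Phi_2\Phi_3^2+6x_\mu^2\Phi_2^4]$.

We denote by $\mu_*$ the minimizer of $\cP$, which is unique \cite{ACunique}, and by $x_*$ its distribution function. It is classical that $\Xi_{\mu_*}$ vanishes on the support of $\mu_*$ \cite{ACprop}.

\begin{proposition}[\cite{Lopatto,Pei}]\label{p.inputs}
The following holds.
\begin{enumerate}
\item The support of $\mu_*$ is an interval $[0,q_*]$ with $0<q_*<1$. On $[0,q_*)$, the measure $\mu_*$ has a density $\rho\in C^\infty([0,q_*])$, and $\rho(0)>0$.
\item For every $\mu$, we have $\partial_y^4\Phi_\mu(0,0)\le-c$.
\item For every $\mu$, on any open interval where $x_\mu$ equals a constant $m>0$, we have $\Xi_\mu'''\ge10^{-3}\beta^6m^2\,\E[\Phi_2^4]$.
\end{enumerate}
\end{proposition}

Part (1) is \cite[Theorem~1.1]{Lopatto}, together with \cite[Theorem~1]{Pei} for the positivity of $\rho(0)$. Part (2) is the strict sign of the fourth derivative stated in the introduction of \cite{Pei}. Part (3) is the statement ``curvature on plateaus'' in the theorem of \cite{Pei} on constrained minimizers at every $\beta>1$; its proof there invokes an inequality from a further unrefereed preprint. We use (2) and (3) only for the upper bound, in the form
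\begin{equation}\label{e.A}
\sA_\mu(q)\ge c\,x_\mu(q)^2
\qquad\text{and}\qquad
\sA_\mu(q)\ge c-C\bigl(q+x_\mu(q)\bigr).
\end{equation}
The first inequality follows from (3) by making $x_\mu$ constant on a shrinking neighborhood of $q$. The second follows from (2) and the formula for $\sA_\mu$.

We fix $y_1>0$ such that $4y_1<q_*$ and $\rho\ge c$ on $[0,4y_1]$. For $\theta\in(0,1)$, we denote by $\mu^\theta$ the measure with distribution function $\max(x_*,\theta)$.

\subsection{The interpolating system}
Let $\Pr_\theta$ be the set of probability measures on $[0,1]$ with mass at least $\theta$ at the origin. We write $\mu\in\Pr_\theta$ as $\theta\delta_0+\nu$, where $\nu$ is the image of the Lebesgue measure under a nondecreasing map $Q:(\theta,1)\to[0,1]$. We call $Q$ a \emph{path}, and its argument a \emph{level}. We write $x=x_\mu$, so that $x(Q(u))\ge u$.

For $\eps\in[0,1]$, we set
\[
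t:=1-\eps,\qquad n:=N\eps.
\]
Let $U:[0,1]\times\R^N\to\R$ solve
\[
-\partial_qU=\frac{\beta^2\eps}{2}\left(\Delta U+x(q)|\nabla U|^2\right),
\qquad
U(1,y)=\log\Bigl(2^{-N}\sum_\sigma e^{\sqrt tH_N(\sigma)+y\cdot\sigma}\Bigr),
\]
and define
\[
G(\eps,\mu):=\frac1\theta\log\E\left[e^{\theta U(0,0)}\right]-\frac{\beta^2n}{2}\int_0^1q\,x(q)\,\d q.
\]
Thus $G(1,\mu)=N\cP(\mu)$ and $G(0,\mu)=p_N(\theta)$.

We denote by $\EE$ the expectation for the following experiment. First, sample $g$ with density proportional to $e^{\theta U(0,0)}$ with respect to the Gaussian measure. Next, run the diffusion $\d X_q=\beta^2\eps\,x(q)\nabla U(q,X_q)\,\d q+\beta\sqrt\eps\,\d B_q$ from $X_0=0$. Finally, sample $\sigma$ with weights proportional to $e^{\sqrt tH_N(\sigma)+X_1\cdot\sigma}$. Variances and $L^p$ norms of random variables refer to this law. Let $\cF_q$ be generated by $g$ and $(X_{q'})_{q'\le q}$. We denote by $M_q$ and $\sC_q$ the conditional mean and covariance of $\sigma$ given $\cF_q$, and we set
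\[
\sH_q:=\nabla^2U(q,X_q),\qquad r_q:=\frac{|M_q|^2}{N},\qquad\Gamma(q):=\EE[r_q].
\]
We have $\Gamma(0)=0$ by symmetry, and $\Gamma(1)<1$.

Replicas are indexed by the leaves of a finite rooted tree. The root has level $0$, the leaves have level $1$, and the levels of the branching nodes increase away from the root. We write $i\wedge j$ for the node at which two leaves split, and $u_{ij}$ for its level. Given the tree, each leaf carries a copy of $(g,X,\sigma)$. If $u_{ij}>\theta$, the copies $i$ and $j$ share $g$ and share $X$ up to time $Q(u_{ij})$, after which they evolve independently. If $u_{ij}\le\theta$, they are independent.

This is the conditional law, given their genealogy, of replicas sampled from the Gibbs measure built on a continuous Poisson--Dirichlet cascade; see \cite{BS}, \cite[Chapters~2 and~4]{pan} and \cite{CM}. The law of the genealogy does not depend on the Hamiltonian. Given the tree spanned by $p$ leaves, the next leaf branches off at a point with law
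\begin{equation}\label{e.tree}
\frac1p\Bigl(\text{length measure}+\sum_{\text{nodes }o}(\text{number of children of }o-1)\,(\text{level of }o)\,\delta_o\Bigr).
\end{equation}
For fixed $N$, all these objects depend continuously on $\mu$. It therefore suffices to check identities and inequalities between them when $Q$ is a step function.

We write $R_u=\sigma^1\cdot\sigma^2/N$ for the overlap of two replicas with $u_{12}=u$.

\begin{lemma}[Basic identities]\label{l.basic}
We have
\begin{equation}\label{e.sumrule}
\partial_\eps G(\eps,\mu)=\frac{\beta^2N}{4}\int_\theta^1\EE\left[(R_u-Q(u))^2\right]\d u.
\end{equation}
The process $\sC_q+\beta^2\eps\int_0^q\sH^2$ is a martingale, the function $\Gamma$ is $C^1$, and
\begin{equation}\label{e.HC}
\Gamma'(q)=\frac{\beta^2\eps}{N}\EE\left[\Tr\sH_q^2\right],
\qquad x(q)\sC_q\preceq\sH_q\preceq\sC_q.
\end{equation}
The map $G(\eps,\cdot)$ is convex on $\Pr_\theta$. Its derivatives with respect to $x$ in a direction $f$ satisfy
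\begin{align}
DG[f]&=\frac{\beta^2n}{2}\int_0^1f(q)(\Gamma(q)-q)\,\d q,\label{e.first}\\
D^2G[f,f]&\le s_f^2+2\beta s_f\Bigl(n\int_0^1f^2\,\Gamma\Bigr)^{1/2},
\qquad s_f^2:=\Var\Bigl(\frac{\beta^2n}{2}\int_0^1f(q)r_q\,\d q\Bigr).\label{e.second}
\end{align}
\end{lemma}

\begin{proof}
The identity \eqref{e.sumrule} is Guerra's sum rule, obtained by Gaussian integration by parts; see \cite[Section~2.1]{CGKLM} for the version with the parameter $\theta$. By It\^o's formula, we have $M_q=\nabla U(q,X_q)$ and $\d M_q=\beta\sqrt\eps\,\sH_q\,\d B_q$, as well as
\[
\sC_q=\EE\Bigl[\sH_1+\beta^2\eps\int_q^1\sH^2\Bigm|\cF_q\Bigr],
\qquad
\sH_q=\EE\Bigl[\sH_1+\beta^2\eps\int_q^1x\,\sH^2\Bigm|\cF_q\Bigr].
\]
This gives \eqref{e.HC}. The control representation of \cite{ACunique} reads
\[
U(0,0)=\sup_{\alpha}\E_B\Bigl[U\Bigl(1,\beta^2\eps\int_0^1x\alpha+\beta\sqrt\eps B_1\Bigr)-\frac{\beta^2\eps}{2}\int_0^1x|\alpha|^2\Bigr].
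\]
It shows that $U(0,0)$ is convex in $x$, and hence so is $G$. The same representation at time $q$ shows that $U(q,y)$ is jointly convex in $(g,y)$.

The derivative of $U$ in the direction $f$ is $\dot U(q,y)=\frac{\beta^2n}{2}\EE[\int_q^1fr\mid g,X_q=y]$, which gives \eqref{e.first}. Differentiating the equation once more yields
\[
D^2G[f,f]=\theta\Var\dot U(0,0)+\beta^2\eps\,\EE\int_0^1\left(x|\nabla\dot U|^2+2fM\cdot\nabla\dot U\right)\d q.
\]
Since $s_f^2=\Var\dot U(0,0)+\beta^2\eps\,\EE\int_0^1|\nabla\dot U|^2$, the bound \eqref{e.second} follows from the Cauchy--Schwarz inequality.
\end{proof}

The next bound is due to \cite{AL}. It follows quickly from the previous lemma.

\begin{lemma}\label{l.theta}
For small $\theta$ and every $\eps$, we have $p_N(\theta)\le G(\eps,\mu^\theta)\le N\sP+CN\theta^5$.
\end{lemma}

\begin{proof}
By \eqref{e.sumrule}, it suffices to show that $\cP(\mu^\theta)\le\sP+C\theta^5$. We apply \eqref{e.first} and \eqref{e.second} with $N=\eps=1$, in which case $G=\cP$ and the formulas hold for all probability measures. The function $f=(\theta-x_*)_+$ is bounded by $\theta$ and supported in $[0,C\theta]$, so the first derivative at $\mu_*$ vanishes. Along the segment from $\mu_*$ to $\mu^\theta$, we have $r_q\le Y_q^2$, and thus $\|r_q\|_2\le Cq$. Hence $s_f\le C\theta^3$ and $\int f^2\Gamma\le C\theta^4$, and the second derivative is at most $C\theta^5$.
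\end{proof}

\section{Concentration of the overlap}\label{s.conc}

From now on, we assume that $\theta,\eps\ge1/N$. For a level $u\in(\theta,1)$, we set
\begin{gather*}
\gamma(u):=\Gamma(Q(u))=\EE[R_u],\qquad\kappa(u):=\Gamma'(Q(u)),\\
\bar r_u:=r_{Q(u)}-\gamma(u),\qquad\omega_u:=R_u-r_{Q(u)}.
\end{gather*}
The variable $\omega_u$ is centered conditionally on $\cF_{Q(u)}$. We also write
\[
v(u):=\EE[\bar r_u^2],\qquad m(u):=\|R_u-\gamma(u)\|_3,\qquad
V:=\int_\theta^1\Var(R_u)\,\d u,
\]
and $I_a:=(a,2a]\cap(\theta,1)$ for $a\in[\theta,1)$. Following \cite{AL}, we introduce
\[
L_q:=\frac1N\Bigl(\sigma\cdot M_q-\frac12|M_q|^2\Bigr).
\]

\begin{lemma}[Brascamp--Lieb estimates]\label{l.BL}
For every bounded function $k$ and every level $u$,
\begin{align}
\Var\Bigl(\int k(u)L_{Q(u)}\,\d u\Bigr)&\le\frac Cn\int k(u)^2\frac{\kappa(u)}{u}\,\d u,\label{e.BL}\\
\EE[\omega_u^2]&\le\frac{C\kappa(u)}{nu^2},\label{e.omega}\\
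\EE\Bigl[\Bigl(\int k(u)\bar r_u\,\d u\Bigr)^2\Bigr]&\le\frac{C\log N}{n}\int k(u)^2\frac{\kappa(u)}{u}\,\d u.\label{e.BLr}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $Q$ is a step function, so that only finitely many Gaussian variables are involved. By Girsanov's theorem, the law of $(g,X)$ given $\sigma$ has a density proportional to
\[
\exp\Bigl(\sqrt tH_N(\sigma)+X_1\cdot\sigma-\int_\theta^1U(Q(u),X_{Q(u)})\,\d u\Bigr)
\]
with respect to a Gaussian measure. The first two terms are linear in $(g,X)$. Let $\mathcal Q_q\ge0$ be the Hessian of $U(q,X_q)$ in these variables. By the Cauchy--Schwarz inequality for the Hessian of $U(q,\cdot)$ in $(g,y)$, the derivative of $M_q$ in a direction $h$ satisfies
\begin{equation}\label{e.CS}
|z\cdot\partial_hM_q|^2\le(z\cdot\sH_qz)\,\mathcal Q_q(h,h)\qquad\text{for every }z\in\R^N.
\end{equation}
We have $N\partial_hL_q=(\sigma-M_q)\cdot\partial_hM_q$. The Brascamp--Lieb inequality \cite{BL} therefore bounds the conditional variance of $\int kL_Q$ by the conditional expectation of
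\[
N^{-2}\int k(u)^2\,(\sigma-M_{Q(u)})\cdot\sH_{Q(u)}(\sigma-M_{Q(u)})\,\d u.
\]
The model is invariant under the gauge transformations that flip the sign of a given spin together with its couplings and its field. Hence the conditional mean of $\int kL_Q$ does not depend on $\sigma$. Averaging over $\sigma$ and using that $\Tr(\sH_q\sC_q)\le\Tr(\sH_q^2)/x(q)$, we obtain \eqref{e.BL}.

Now consider two replicas that split at time $q=Q(u)$, and condition on $(\sigma^1,\sigma^2)$. Up to linear terms, the logarithm of the density is
\[
-x(q)U(q,X_q)-\int_{[0,q]}U(q',X_{q'})\,\d\nu(q')-\sum_{i=1}^2\int_{(q,1]}U(q',X^i_{q'})\,\d\nu(q').
\]
The conditional mean of $(\sigma^1-\sigma^2)\cdot M_q$ is antisymmetric in $(\sigma^1,\sigma^2)$. By gauge invariance, it only depends on the coordinatewise product $\sigma^1\sigma^2$, so it vanishes. We apply the Brascamp--Lieb inequality and \eqref{e.CS}, using only the curvature $x(q)\mathcal Q_q$. This gives
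\[
\EE[M_q\cdot\sC_qM_q]\le\EE[\Tr(\sH_q\sC_q)]/x(q).
\]
Since $N^2\EE[\omega_u^2]=\EE[2M_q\cdot\sC_qM_q+\Tr\sC_q^2]$, the bound \eqref{e.omega} follows from \eqref{e.HC}.

Finally, $r_q=2L_q-2M_q\cdot(\sigma-M_q)/N$, and the last term has $L^2$ norm at most $2\|\omega_u\|_2$. We obtain \eqref{e.BLr} from \eqref{e.BL}, \eqref{e.omega}, and the Cauchy--Schwarz inequality for the measure $\d u/u$.
\end{proof}

To pass from averages to single levels, we observe that $2\EE[L_{q'}]=\Gamma(q')$, and that
\[
2\EE[L_{q'}\mid\cF_q]=
\begin{cases}
\EE[r_{q'}\mid\cF_q]\ge r_q&\text{if }q'\ge q,\\
r_q-|M_q-M_{q'}|^2/N\le r_q&\text{if }q'\le q.
\end{cases}
\]
Hence, if $J$ is a set of levels on which $Q\ge q$, then \eqref{e.BL} gives
\begin{equation}\label{e.sandwich}
\EE\Bigl[\bigl(r_q-\sup_J\gamma\bigr)_+^2\Bigr]\le\frac{C}{n|J|^2}\int_J\frac{\kappa(u)}{u}\,\d u.
\end{equation}
If instead $Q\le q$ on $J$, then the same bound holds for $(\inf_J\gamma-r_q)_+$.

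\begin{lemma}[Covering bound]\label{l.cover}
Let $I\subseteq I_a$ be an interval on which $\kappa\le3$ almost everywhere. If $E\subseteq I$ and $\gamma(E)$ is covered by $\mathcal N$ intervals of length $h$, then
\[
\int_E\EE\left[(|\bar r_u|-h)_+^2\right]\d u\prec\frac{\mathcal N}{na}.
\]
\end{lemma}

\begin{proof}
The preimage in $I$ of one of the covering intervals is an interval $J$. For $u\in J$, we apply \eqref{e.sandwich} to the parts of $J$ on either side of $u$. This bounds the integrand by the minimum of $1$ and $C/(na\operatorname{dist}(u,\partial J))$, whose integral over $J$ is at most $C(na)^{-1}\log N$.
\end{proof}

These estimates deteriorate at small levels. To compensate, we use that the overlap is itself small there. This requires $\nu$ to have some mass at each scale.

\begin{definition}\label{d.regular}
Let $y_0\in[\theta,1]$. We say that $(\theta,\eps,Q)$ is \emph{regular above $y_0$} if
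\[
\int_{I_a}\kappa\prec a\ \text{ for all }a,\qquad
\Gamma(q)\prec q+y_0\ \text{ for all }q,\qquad
\nu([y,4y])\succ y\ \text{ for all }y\in[y_0,y_1].
\]
\end{definition}

Regularity implies that $\int_\theta^1\kappa(u)\,\d u/u\prec1$, and that
\begin{equation}\label{e.Qsmall}
Q(u)+\gamma(u)\prec u+y_0.
\end{equation}

\begin{lemma}[Third moments]\label{l.third}
Assume regularity above $y_0$, and let $I\subseteq I_a$ be an interval on which $\kappa\le3$ almost everywhere. Then
\[
\int_Im^3\prec\frac{a+y_0}{na}.
\]
If in addition $y_0^2\le\theta$, then $\int_Im^2\prec n^{-2/3}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that there is $L\prec1$ such that, for every $y\ge\max(8y_0,2Q(u))$,
\begin{equation}\label{e.tail}
\EE\left[(|R_u|-Ly)_+^2\right]\prec\frac1{ny^2}.
\end{equation}
By taking $L\ge1/y_1$, we may assume that $y\le y_1$. Fix $z\in\R^N$ and $q\in[y,1]$. By Lemma~\ref{l.basic} and Jensen's inequality, the function $\psi(q')=\EE[z\cdot\sC_{q'}z\mid\cF_{q/2}]$ satisfies $\psi'\le-\beta^2\eps x^2\psi^2/|z|^2$ on $[q/2,q]$. Since $x(q/2)\succ q$, we get
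\begin{equation}\label{e.vector}
\EE[z\cdot\sC_qz\mid\cF_{q/2}]\prec\frac{|z|^2}{\eps q^3}.
\end{equation}
Let $q_i=2^iy$, and write $M_{(i)}=M_{q_i}$ if $q_i\le1$ and $M_{(i)}=\sigma$ otherwise. We have
\[
NR_u=M^1_{(0)}\cdot M^2_{(0)}+\sum_{i:\,q_i\le1}\Bigl((M^1_{(i+1)}-M^1_{(i)})\cdot M^2_{(i+1)}+M^1_{(i)}\cdot(M^2_{(i+1)}-M^2_{(i)})\Bigr).
\]
The two replicas evolve independently after time $y/2$, and $\EE|M_{(i+1)}|^2\prec Nq_i$. By \eqref{e.vector}, the $i$th summand has second moment $\prec N^2/(nq_i^2)$. The first term is at most $N\max(r_y^1,r_y^2)$ in absolute value. Applying \eqref{e.sandwich} with $J=\{y\le Q\le4y\}$ gives $\EE[(r_y-\Gamma(4y))_+^2]\prec1/(ny^2)$. As $\Gamma(4y)\prec y$, this proves \eqref{e.tail}.

\smallskip
\emph{Step 2.} By \eqref{e.Qsmall}, there is $\bar y\prec a+y_0$ that exceeds $a$, $8y_0$, and the values of $2Q$ and $\gamma$ on $I$. Summing \eqref{e.tail} over $y=2^i\bar y$, we see that the event $\{|R_u|>2L\bar y\}$ contributes $\prec1/(na)$ to $m(u)^3$. On the complement of this event, we have $|R_u-\gamma(u)|\le3L\bar y$, and therefore
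\[
|R_u-\gamma(u)|^3\le CN^{-3}+CL\bar y\,\omega_u^2+C\sum_hh\,(|\bar r_u|-h)_+^2,
\]
where $h$ ranges over the powers of two in $[N^{-1},3L\bar y]$. We integrate over $I$, using \eqref{e.omega} and Lemma~\ref{l.cover} with $\mathcal N\le1+\bar y/h$. This gives the first claim. By H\"older's inequality, we then have $\int_Im^2\prec n^{-2/3}a^{-1/3}(a+y_0)^{2/3}$, which gives the second.
\end{proof}

\section{A second-order cavity equation}\label{s.cavity}

If the overlap did not fluctuate, then each spin would feel a cascade field with path
\[
\tQ:=\eps Q+t\gamma.
\]
Let $\tilde\mu\in\Pr_\theta$ be the corresponding measure, and let $\tilde x$ be its distribution function. We write $\Xi$, $\sa$, $\sfb$, $\sA$ for the functions of Section~\ref{s.interp} associated with $\tilde\mu$, and we set
\[
\Theta(u):=\sa(\tQ(u))-u\,\sfb(\tQ(u)).
\]
By \eqref{e.Xi}, this is $\Xi''(\tQ(u))$ unless $\tQ(u)$ is an atom of $\tilde\mu$.

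\begin{proposition}[Cavity equation]\label{p.cavity}
Assume regularity above $y_0$. For almost every $u\in(\theta,1)$, we have
\begin{equation}\label{e.cavity}
\eps(\gamma(u)-Q(u))=\Xi(\tQ(u))+\frac{t^2}{2}\Theta(u)v(u)+\Lambda(u)+e(u).
\end{equation}
Here the total variation of $\Lambda$ is $\prec V+N^{-1}$, and there is a function $e_0$ such that
\begin{equation}\label{e.error}
|e(u)|\le e_0(u)+Cm(u)\Bigl(m(u)^2+\int_\theta^1m^2\Bigr),
\qquad\int_{I_a}e_0\prec\frac{a+y_0}{na}\quad\text{for all }a.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The expansion.} Write $\tau=\sigma_N$ and $H_N=H'+\tau h$, where $H'$ and $h$ do not depend on $\sigma_N$. The covariance of $h$ is $\beta^2R^-$, where $R^-_{ij}:=N^{-1}\sum_{k<N}\sigma^i_k\sigma^j_k$. Let $z$ be an independent Gaussian field on the cascade, with covariance $\gamma(u_{ij})\mathbf 1_{\{u_{ij}>\theta\}}$. For $\alpha\in[0,1]$, we replace $h$ by $\sqrt\alpha\,h+\sqrt{1-\alpha}\,\beta z$, and denote by $\EE_\alpha$ the resulting expectation. Thus $\EE_1=\EE$. Under $\EE_0$, given the tree, the last spin is independent of the other spins and follows the one-spin model with measure $\tilde\mu$.

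Set $\delta_{ij}:=(R^-_{ij}-\gamma(u_{ij}))\mathbf 1_{\{u_{ij}>\theta\}}$ and $d_{ij}:=\tau^i\tau^j\delta_{ij}$. For a function $f$ of $p$ replicas, Gaussian integration by parts gives
\begin{equation}\label{e.deriv}
\frac{\d}{\d\alpha}\EE_\alpha[f]=\beta^2t\,\EE_\alpha\Bigl[f\Bigl(\sum_{i<j\le p}d_{ij}-p\sum_{i\le p}d_{i,p+1}+\frac{p(p+1)}{2}d_{p+1,p+2}\Bigr)\Bigr].
\end{equation}
Since the law of the tree does not depend on $\alpha$, this also holds conditionally on the tree of the first $p$ replicas. Each $|d_{ij}|$ is at most $2$. By Gronwall's lemma, the conditional moments of $|\delta_{ij}|$ under $\EE_\alpha$ are therefore at most $C$ times those under $\EE_1$.

We now condition on $u_{12}=s$, and call $o$ the node $1\wedge2$. Primes denote derivatives in $\alpha$. By symmetry between the sites and Taylor's formula,
\begin{equation}\label{e.taylor}
\gamma(s)=\EE_1[\tau^1\tau^2]=\tQ(s)+\Xi(\tQ(s))+\EE_0'[\tau^1\tau^2]+\int_0^1(1-\alpha)\EE_\alpha''[\tau^1\tau^2]\,\d\alpha.
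\end{equation}
We will also need the quantity
\begin{equation}\label{e.D0}
D(s):=\EE_0[\delta_{12}]=-\frac{\gamma(s)}{N}-\int_0^1\EE_\alpha'[\delta_{12}]\,\d\alpha.
\end{equation}

By \eqref{e.tree}, for each combinatorial type of tree, the levels $\mathbf u$ of the nodes other than $o$ have a polynomial density on the region where the levels increase away from the root. Hence each of $\EE_\alpha''[\tau^1\tau^2]$ and $\EE_\alpha'[\delta_{12}]$ is a sum of a bounded number of \emph{terms}
\begin{equation}\label{e.term}
\int\pi(s,\mathbf u)\,\EE_\alpha\left[\Pi\,\delta_{ij}\delta_{kl}\mid s,\mathbf u\right]\d\mathbf u.
\end{equation}
Here the type is fixed and has at most six leaves, $\pi$ is a polynomial, and $\Pi$ is a product of copies of $\tau$. If $o$ has more than two children, then $\pi$ is divisible by $s$. We say that the factor $\delta_{ij}$ is \emph{local} if $i\wedge j=o$.

In the one-spin model, the conditional expectation of a product of spins descending from a point of the tree is a $C$-Lipschitz function of the field $Y$ at this point. By It\^o's formula, the coefficient
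\[
k(s,\mathbf u):=\pi(s,\mathbf u)\,\EE_0[\Pi\mid s,\mathbf u]
\]
thus satisfies, within its region of definition,
\begin{equation}\label{e.coef}
|k|\le C,\qquad|k(s,\mathbf u)-k(s',\mathbf u)|\le C\bigl(|s-s'|+|\tQ(s)-\tQ(s')|\bigr).
\end{equation}

\smallskip
\emph{Step 2. Terms with no local factor.} We show that such a term has total variation $\prec V+N^{-1}$ as a function of $s$.

Fix $\mathbf u$, so that $s$ ranges over an interval, and let $u$ and $u'$ be the levels of $i\wedge j$ and $k\wedge l$. Condition on the replicas that do not descend from $o$. Neither pair splits at $o$, so we can write $\Pi\delta_{ij}\delta_{kl}=\prod_bF^b$, where $b$ ranges over the children of $o$, and $F^b$ only depends on the conditioning and on the descendants of $b$. Let $F^b_s$ be the conditional expectation of $F^b$ when we also reveal the ancestral line of $o$ up to level $s$. These are martingales in $s$, and the expectation in \eqref{e.term} equals $\EE_\alpha[\prod_bF_s^b]$.

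Take a finite partition of the range of $s$, and expand each increment of the product. The summands that contain exactly one martingale increment have mean zero. Writing $[F^b]$ for the sum of the squared increments, we deduce that the variation along the partition is at most
\[
C\,\EE_\alpha\Bigl[\prod_b\Bigl(\sup_s|F^b_s|+[F^b]^{1/2}\Bigr)\Bigr]\le C_{(p_b)}\prod_b\EE_\alpha\left[|F^b|^{p_b}\right]^{1/p_b}.
\]
This holds for any $p_b\in(1,\infty)$ with $\sum_b1/p_b\le1$, by the inequalities of H\"older, Doob and Burkholder. For a small $\iota>0$, we take $p_b=1+\iota$ if $F^b$ contains both factors $\delta$, we take $p_b=2+2\iota$ if it contains one of them, and we take $p_b$ large otherwise. All the variables are bounded and $\iota$ is arbitrary, so the variation is
\[
\prec\Var(R_u)+\Var(R_{u'})+N^{-1}.
\]
The expectation itself satisfies the same bound, which accounts for the factor $\pi$ and for the jumps at the two ends of the range of $s$. Integrating over $\mathbf u$ proves the claim. We put all these terms in $\Lambda$.

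\smallskip
\emph{Step 3. Reduction of the other terms.} In a term with a local factor, we replace $\EE_\alpha[\Pi\delta_{ij}\delta_{kl}]$ by $\EE_0[\Pi\delta_{ij}\delta_{kl}]=\EE_0[\Pi]\,\EE_0[\delta_{ij}\delta_{kl}]$. We then replace the last expectation by $\EE_1[\delta_{ij}\delta_{kl}]$, and $R^-$ by the full overlap. By \eqref{e.deriv}, the error is $O(N^{-1})$ plus a bounded number of expectations of products of three factors $|\delta|$, one of which is local. By H\"older's inequality, it is at most
\[
CN^{-1}+Cm(s)\Bigl(m(s)^2+\int_\theta^1m^2\Bigr),
\]
and we put it in $e$. We are left with expressions of the form
\begin{equation}\label{e.reduced}
\int k(s,\mathbf u)\,\EE\left[(\bar r_o+\omega_{ij})(\bar r_{o'}+\omega_{kl})\mid s,\mathbf u\right]\d\mathbf u,
\end{equation}
where $i\wedge j=o$ and $k\wedge l=o'$. Here $\bar r_o$ and $\omega_{ij}$ denote the variables $\bar r$ and $\omega$ attached to a node and to a pair of leaves, respectively.

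\smallskip
\emph{Step 4. Terms with exactly one local factor.} We show that if $o'\ne o$, then the $L^1(\d s)$ norm of \eqref{e.reduced} is $\prec1/n$.

We multiply \eqref{e.reduced} by an arbitrary function $\chi(s)$ with $|\chi|\le1$. We then integrate over $s$ and over the level $u$ of $o'$, keeping the other levels fixed. By Lemma~\ref{l.BL} and regularity,
\begin{equation}\label{e.halves}
\int_\theta^1\|\omega_u\|_2\,\d u\prec n^{-1/2},
\qquad
\Bigl\|\int f(u)\bar r_u\,\d u\Bigr\|_2\prec n^{-1/2}\sup|f|.
\end{equation}
The first of these bounds handles the product $\omega_{ij}\omega_{kl}$.

For the product $\omega_{ij}\bar r_{o'}$, we choose a leaf descending from $o'$, taking it to be $i$ or $j$ if possible. The node $o'$ is not a branching point of the tree spanned by this leaf and by $i,j$. The joint law of these replicas thus does not depend on $u$, and $\bar r_{o'}$ is the process $\bar r_u$ along the chosen leaf. We can therefore move the integral over $u$ inside the expectation, and conclude by the Cauchy--Schwarz inequality and \eqref{e.halves}. The product $\bar r_o\omega_{kl}$ is treated in the same way, with the roles of $s$ and $u$ exchanged.

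For the product $\bar r_o\bar r_{o'}$, we choose a leaf descending from each node, taking the same leaf if one node descends from the other. The corresponding processes $\bar r$ and $\bar r'$ have a joint law that does not depend on $(s,u)$. We need to bound
\[
\int\chi(s)\,\EE[\bar r_sZ_s]\,\d s,\qquad\text{where }Z_s:=\int k(s,\mathbf u)\,\bar r'_u\,\d u.
\]
The last integral is over an interval that is either fixed or has $s$ as an endpoint. Set $\ell(s):=s+\tQ(s)+\int_\theta^s\kappa(u)\,\d u/u$. This function is increasing, and $\ell\prec1$. By \eqref{e.BLr} and \eqref{e.coef}, for every interval $J$,
\[
\|Z_s\|_2^2\prec\frac1n,\qquad
\|Z_s-Z_{s'}\|_2^2\prec\frac{|\ell(s)-\ell(s')|}{n},\qquad
\Bigl\|\int_J\chi(s)\bar r_s\,\d s\Bigr\|_2^2\prec\frac{\osc_J\ell}{n}.
\]
For each integer $p\ge0$, we partition the range of $s$ according to the value of $\lfloor2^p\ell(s)\rfloor$. Let $Z^{(p)}$ be obtained by freezing $Z$ at one point of each interval of this partition. There are $\prec2^p$ such intervals, and on each of them $Z^{(p)}-Z^{(p-1)}$ is constant with $L^2$ norm $\prec(2^pn)^{-1/2}$. Hence this difference contributes $\prec1/n$, and so does $Z^{(0)}$. We stop when $2^p\ge N^2$, at which point the remainder contributes $\prec1/N$.

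This proves the claim. We put all these terms in $e$, and add their absolute values to $e_0$.

\smallskip
\emph{Step 5. Terms with two local factors.} In this case, the expectation in \eqref{e.reduced} is $v(s)+O(\EE[\omega_s^2])$. We claim that
\[
|k(s,\mathbf u)|\le C(s+\tQ(s)).
\]
This is clear if $o$ has more than two children. Otherwise, each child carries an odd number of the spins in $\Pi$, counted with multiplicity: three in $\EE''_\alpha[\tau^1\tau^2]$, and one in $\EE_\alpha'[\delta_{12}]$. The conditional expectation of their product is an odd Lipschitz function of the field at $o$. Thus $|\EE_0[\Pi]|\le C\E[Y_{\tQ(s)}^2]\le C\tQ(s)$, as claimed. By \eqref{e.omega} and \eqref{e.Qsmall}, the contribution of $\EE[\omega_s^2]$ is therefore $\prec(s+y_0)\kappa(s)/(ns^2)$, and we can add it to $e_0$.

It remains to compute the total coefficient of $v(s)$. In $\EE_\alpha'[\delta_{12}]$, it vanishes. Indeed, by \eqref{e.tree}, the events $1\wedge3=o$ and $3\wedge4=o$ have probabilities $1/2$ and $1/3$, and the weights in \eqref{e.deriv} give $1-4/2+3/3=0$.

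In $\EE_\alpha''[\tau^1\tau^2]$, the coefficient is $t^2\widehat\Theta$, where $\widehat\Theta$ only involves the one-spin model. For fixed $s$, it is a continuous function of $\tilde\mu$ and of $y=\tQ(s)$. To identify it, we may thus suppose that the path jumps at level $s$, and that $y$ lies in the interior of the jump. For small $\iota,\iota'>0$, consider the one-spin model whose path equals $y+\alpha\iota$ on $(s-\iota',s+\iota')$, and equals $\tQ$ elsewhere. The formula \eqref{e.deriv} holds for this model, with $t\delta_{ij}$ replaced by $\iota\mathbf 1_{\{|u_{ij}-s|<\iota'\}}$.

As $\iota'$ tends to zero, the expectation of $\tau^1\tau^2$ converges to $y+\alpha\iota+\Xi(y+\alpha\iota)$. In its second derivative in $\alpha$, every term with a non-local factor is $O(\iota')$, uniformly in $\alpha$. Hence $\widehat\Theta=\Xi''(y)$. Since $\tilde x=s$ near $y$, this equals $\sa(y)-s\,\sfb(y)=\Theta(s)$.

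\smallskip
\emph{Step 6. Conclusion.} By independence under $\EE_0$ and by \eqref{e.coef}, we have
\[
\EE_0'[\tau^1\tau^2]=k_0(s)D(s)+\int_\theta^1k_1(s,u)D(u)\,\d u,
\]
where $|k_0|\le C$ and the total variation of $k_1(\cdot,u)$ is at most $C$. By \eqref{e.D0}, we have $\int|D|\le C(V+N^{-1})$, so we can put the integral in $\Lambda$. Every term of $\EE_\alpha'[\delta_{12}]$ has a local factor. Hence $D$ satisfies \eqref{e.error} by Steps 3 to 5, and we can put $k_0D$ in $e$. Since $\gamma-\tQ=\eps(\gamma-Q)$, the identity \eqref{e.taylor} becomes \eqref{e.cavity}.
\end{proof}

\section{Upper bound on the correction}\label{s.upper}

Throughout this section, we fix $\eta\in(0,1/100)$ and take $N$ large. We let $\theta$ and $w$ be powers of two within a factor of two of $N^{-4/25}$ and $N^{-1/5}$ respectively, and we set
\[
\Delta:=N^{1/5+5\eta},\qquad K:=(\log N)^2.
\]

\begin{proposition}\label{p.upper}
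For every sufficiently large $N$, we have $p_N(\theta)\ge N\sP-2\Delta$.
\end{proposition}

\subsection{The penalized problem}
We cut $(\theta,1)$ into intervals of length $w$. We further split the last one into intervals of lengths $w/2,w/4,\dots$, until the remaining piece has length at most $1/N$. We call the resulting intervals \emph{blocks}. Each block is at most twice as long as the next one. From now on, $a$ ranges over the powers of two in $[\theta,1/2]$.

For a block $J\subseteq I_a$, we set $\lambda_J:=N^{4\eta}w^3/a$, and we define a convex function $\phi_J$ by
\[
\phi_J(0)=0,\qquad\phi_J'(y)=\min(\eps y,\lambda_J).
\]
Given centers $z_J\in[0,1]$, our first penalty encourages $Q$ to be constant on each block:
\[
\Pen_1:=\sum_J\int_J\phi_J(Q(u)-z_J)\,\d u.
\]

Our second penalty enforces regularity. Let $\varphi:\R\to[0,1]$ be the square of a nonzero smooth function supported in $[1,2]$, so that $(\varphi')^2\le C\varphi$. Let $y$ range over the powers of two in $[N^{-2/15},2y_1]$, and choose $c_0>0$ such that $\int\varphi(q/y)\,\d\mu^\theta(q)\ge c_0y$ for each of them. With $\hat\eps:=\min(\eps,w^2)$, we set
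\[
\Pen_2:=\frac{\hat\eps}{K^2}\sum_yy^3\beta_y^2,
\qquad\text{where }
\beta_y:=\Bigl(c_0-\frac Ky\int\varphi(q/y)\,\d\nu(q)\Bigr)_+.
\]
The first variation of $\Pen_2$ with respect to $\nu$ is
\[
W(q):=-\frac{2\hat\eps}{K}\sum_yy^2\beta_y\,\varphi(q/y).
\]
It satisfies
\begin{equation}\label{e.W}
|W'(q)|\le\frac{C\hat\eps|q|}{K},\qquad|W''|\le\frac{C\hat\eps}{K},\qquad|W'''|\le w,\qquad
\int(W')^2\,\d\nu\le C\eps\,\Pen_2.
\end{equation}
The last bound holds because $\int\varphi(q/y)\,\d\nu\le c_0y/K$ whenever $\beta_y\ne0$. We write $\Pen:=\Pen_1+\Pen_2$, and define
\[
\mathsf g(\eps):=\min_{\mu\in\Pr_\theta}G(\eps,\mu),
\qquad
\mathsf h(\eps):=\min_{Q,(z_J)}\Bigl(G(\eps,\mu)+\frac{\beta^2N}{2}\Pen\Bigr).
\]
Both minima are achieved, by compactness.

\begin{lemma}[Properties of minimizers]\label{l.min}
Let $\eps\in[1/N,1]$ be such that $\mathsf g(\eps)\ge N\sP-\Delta$. Then $\mathsf h(\eps)\le\mathsf g(\eps)+C\Delta/K$, and every minimizer for $\mathsf h(\eps)$ satisfies
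\begin{equation}\label{e.pen}
N\,\Pen\le C\Delta/K.
\end{equation}
For every block $J$ and almost every $u\in J$, we have
\begin{equation}\label{e.opt}
\eps(\gamma(u)-Q(u))=W'(Q(u))+\phi_J'(Q(u)-z_J),\qquad\kappa(u)\le3,
\end{equation}
and
\begin{equation}\label{e.center}
\int_J\phi_J'(Q(u)-z_J)\,\d u=0.
\end{equation}
Moreover, the minimizer is regular above $y_0:=\min\bigl(1,K(\Delta/(N\hat\eps))^{1/3}\bigr)$.
\end{lemma}

\begin{proof}
Let $\mu$ achieve $\mathsf g(\eps)$, and set $\mu':=(1-K^{-1})\mu+K^{-1}\mu^\theta$. By convexity and Lemma~\ref{l.theta}, we have $G(\eps,\mu')\le\mathsf g(\eps)+C\Delta/K$. The penalty $\Pen_2$ vanishes at $\mu'$, and the path of $\mu'$ is at most $CKu$ at level $u$. Taking for $z_J$ the infimum of this path over $J$, we get
\[
\Pen_1\le\sum_a\frac{N^{4\eta}w^3}{a}\cdot w\cdot CKa\le\frac{\Delta}{KN}.
\]
This proves the bound on $\mathsf h$. Since $G\ge\mathsf g$, it also proves \eqref{e.pen}.

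We now consider a minimizer for $\mathsf h(\eps)$. Optimality in $z_J$ gives \eqref{e.center}. In particular, $z_J$ lies in the closed convex hull of $Q(J)$, so the centers are nondecreasing from one block to the next. The numbers $\lambda_J$ are nonincreasing, so $\phi_J'(q-z_J)$ is nonincreasing in $J$ for each $q$. Consequently, among the couplings of $(u,q)$ with given marginals, the monotone one minimizes $\Pen_1$. Our minimizer is thus optimal among all couplings whose first marginal is the Lebesgue measure.

By taking convex combinations of couplings and using \eqref{e.first}, we find that, for almost every $u\in J$, the point $Q(u)$ minimizes
\[
q\mapsto\eps\int_q^1(\Gamma(q')-q')\,\d q'+W(q)+\phi_J(q-z_J)
\]
over $[0,1]$. The derivative of this function is nonpositive at $0$ and positive at $1$, so it vanishes at $Q(u)$. This is the identity in \eqref{e.opt}. The second-order condition gives $\eps\kappa(u)\le2\eps+\sup|W''|\le3\eps$.

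If $y\ge y_0$ is one of the scales in $\Pen_2$, then \eqref{e.pen} gives $\beta_y\le c_0/2$, and hence $\nu([y,2y])\ge cy/K$. By \eqref{e.opt} and \eqref{e.W}, we have $\gamma\le3Q$ almost everywhere. Since $\Gamma$ is nondecreasing, it follows that $\Gamma(q)\le C(q+y_0)$. This proves regularity.
\end{proof}

\subsection{The variance at a minimizer}

\begin{lemma}\label{l.var}
In the setting of Lemma~\ref{l.min}, every minimizer satisfies $nV\le C\Delta/K$.
\end{lemma}

\begin{proof}
By \eqref{e.omega}, we have $n\int\EE[\omega_u^2]\,\d u\le C/\theta$, so it remains to bound $\int v$.

\smallskip
\emph{Step 1. The case $\eps\le w^2$.} Lemma~\ref{l.cover} and \eqref{e.Qsmall} give, for every $h>0$,
\[
\int_{I_a}v\prec ah^2+\frac1{na}\Bigl(1+\frac{a+y_0}{h}\Bigr).
\]
We optimize over $h$, and use that $n\le CN^{3/5}$, $ny_0^3\prec\Delta$ and $y_0\ge\theta$. This yields
\[
n\int_{I_a}v\prec\frac1a+n^{1/3}a^{-1/3}(a+y_0)^{2/3}\prec\frac1\theta+N^{1/5}+\Delta^{1/3}\theta^{-2/3}\prec N^{1/5}.
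\]
Summing over $a$ completes the proof in this case.

\smallskip
\emph{Step 2. Reduction to a covering problem.} From now on $\eps\ge w^2$, so that $y_0\le CKN^{-2/15+5\eta/3}\le\theta^{2/3}$. We fix $a$ and set
\[
l:=wa^{-1/3},\qquad\lambda:=N^{4\eta}l^3.
\]
Then $\lambda_J=\lambda$ for every block $J\subseteq I_a$, and
\begin{equation}\label{e.l}
l\ge w,\qquad\frac{a+y_0}{al}\le\frac2w.
\end{equation}
By Lemma~\ref{l.third}, \eqref{e.error} and H\"older's inequality, the error in the cavity equation satisfies
\begin{equation}\label{e.eL1}
\frac1l\int_{I_a\cup I_{2a}}|e|\prec\frac1{nw},
\end{equation}
where $I_1$ is understood to be empty.

For each power of two $h\in[1/N,1]$, let $E_h:=\{u\in I_a:4h^2\le v(u)<16h^2\}$. The levels outside these sets contribute $O(N^{-2})$. On $E_h$, we have $\EE[(|\bar r_u|-h)_+^2]\ge v(u)/4$. By Lemma~\ref{l.cover}, if $E\subseteq E_h$ and
\begin{equation}\label{e.goal}
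\gamma(E)\text{ is covered by }\mathcal N\prec a/w\text{ intervals of length }h,
\end{equation}
then $\int_Ev\prec1/(nw)$. If $h\ge l$, then the whole of $E_h$ satisfies \eqref{e.goal}, by \eqref{e.Qsmall} and \eqref{e.l}. We thus assume that $h<l$.

We call $u\in J$ \emph{saturated} if $\phi_J'(Q(u)-z_J)=\lambda_J$. At an unsaturated level, \eqref{e.opt} reads
\[
\gamma(u)=2Q(u)-z_J+W'(Q(u))/\eps.
\]
Hence the unsaturated levels of $E_h$ with $|Q(u)-z_J|\le h$ need only $O(1)$ intervals per block, and satisfy \eqref{e.goal}. At the other unsaturated levels of $E_h$, we have $v(u)\le32\phi_J(Q(u)-z_J)/\eps$. By \eqref{e.pen}, their contribution to $\int v$, summed over all $a$ and $h$, is at most $C\Delta/(Kn)$.

\smallskip
\emph{Step 3. Removal of exceptional levels.} We discard the levels $u\in E_h$ at which $|e(u)|>lh^2$, and the levels in the very last block. We also discard each block $J\subseteq I_a$ for which, with $J'$ denoting the next block, one of the following conditions fails:
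\begin{equation}\label{e.good}
\osc_{J\cup J'}\Lambda\le N^\eta lh^2,\qquad
\frac1{|J'|}\int_{J'}|e|\le l^3,\qquad
\frac1{|J'|}\int_{J'}v\le N^\eta l^2.
\end{equation}
Recall that $|J|\le\min(w,2|J'|)$ and that $v\le16h^2\le16l^2$ on $E_h$. By Markov's inequality, \eqref{e.eL1}, and the bound on the total variation of $\Lambda$, the discarded levels contribute
\[
\prec\frac1{nw}+N^{-\eta}V
\]
to $\int_{E_h}v$. Let $E$ be the set of the remaining saturated levels of $E_h$ at which \eqref{e.cavity} and \eqref{e.opt} hold.

\smallskip
\emph{Step 4. The set $E$ satisfies \eqref{e.goal}.} We first absorb $W'$ into $\Xi$. By \eqref{e.W}, the map $T(q):=q+t(W'(q)+\lambda)/\eps$ is a diffeomorphism of $\R$, and $\widehat W:=W'\circ T^{-1}$ satisfies
\[
|\widehat W'|\le C\eps/K,\qquad|\widehat W''|\le Cw.
\]
Fix a block $J$ that meets $E$, and let $\Lambda_J$ be one of the values of $\Lambda$ on $J$. We set
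\[
f:=\Xi-\widehat W+\Lambda_J-\lambda.
\]
For $u$ in a block $B\in\{J,J'\}$, we also set $\psi(u):=\lambda-\phi_B'(Q(u)-z_B)\ge0$. This function vanishes on $E\cap J$, and by \eqref{e.center}, its average over $J'$ is $\lambda$. By \eqref{e.opt}, we have $\tQ=T(Q)-t\psi/\eps$, and therefore $W'(Q)=\widehat W(\tQ)+O(\psi/K)$. On $J\cup J'$, the cavity equation \eqref{e.cavity} thus becomes
\begin{equation}\label{e.local}
f(\tQ(u))+\frac{t^2}{2}\Theta(u)v(u)+\Lambda(u)-\Lambda_J+e(u)=-\bigl(1+O(K^{-1})\bigr)\psi(u).
\end{equation}
In particular,
\begin{equation}\label{e.root}
|f(\tQ(u))|\le C\bigl(|\Theta(u)|+N^\eta l\bigr)h^2\qquad\text{for every }u\in E\cap J.
\end{equation}

We cut the convex hull of $\tQ(J)$ into \emph{cells} of length $l$, the last one possibly shorter. Since $\tQ$ is monotone, \eqref{e.Qsmall} and \eqref{e.l} show that the total number of cells, over all blocks of $I_a$, is $\prec a/w$. On $E$, we have $\gamma=\tQ+\widehat W(\tQ)+\lambda$, which is a Lipschitz function of $\tQ$. It thus suffices to cover the part of $\tQ(E\cap J)$ that lies in a given cell by $O(1)$ intervals of length $h$.

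Let $u_0\in E\cap J$ be such that $y_*:=\tQ(u_0)$ is in the cell. The block has length at most $w\le l$. By \eqref{e.Xi}, we therefore have $f''=\Theta(u_0)+O(l)$ almost everywhere on the cell. Likewise, $\Theta(u)=\Theta(u_0)+O(l)$ for every $u\in J$ such that $\tQ(u)$ is in the cell. We distinguish three cases.

\emph{Case 1: $|\Theta(u_0)|\ge N^\eta l$.} On the cell, $f''$ has a constant sign and $|f''|\ge|\Theta(u_0)|/2$. The set $\{|f|\le C|\Theta(u_0)|h^2\}$ is then contained in two intervals of length $Ch$, and we conclude by \eqref{e.root}.

\emph{Case 2: $|\Theta(u_0)|<N^\eta l$ and $|f'(y_*)|\ge4N^\eta l^2$.} On the cell, we have $|f'|\ge2N^\eta l^2$. The set $\{|f|\le CN^\eta lh^2\}$ is then an interval of length at most $Ch^2/l\le Ch$, and we conclude in the same way.

\emph{Case 3: $|\Theta(u_0)|<N^\eta l$ and $|f'(y_*)|<4N^\eta l^2$.} We show that this cannot happen. By \eqref{e.Qsmall}, we have $y\prec\tilde x(y)+y_0$ for every $y\in[0,1]$. The two inequalities in \eqref{e.A} thus imply that $A:=\inf\sA$ satisfies $A\succ1$. The two blocks $J$ and $J'$ have total length at most $2w$. By \eqref{e.Xi}, for almost every $y$ between $y_*$ and $\sup_{J'}\tQ$, and for every $u\in J'$, we therefore have
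\[
f''(y)\ge-2N^\eta l+A(y-y_*),\qquad\Theta(u)\ge-2N^\eta l.
\]
We integrate the first inequality twice, and use \eqref{e.root} at $u_0$. Writing $\varrho=y-y_*$, we get
\[
f(y)\ge-CN^\eta l^3-4N^\eta l^2\varrho-N^\eta l\varrho^2+\frac A6\varrho^3\ge-N^{3\eta+o(1)}l^3.
\]
By \eqref{e.good}, the average over $J'$ of the left side of \eqref{e.local} is thus at least $-N^{3\eta+o(1)}l^3$. But the average of the right side is at most $-\lambda/2=-N^{4\eta}l^3/2$. This is a contradiction.

\smallskip
\emph{Step 5. Conclusion.} Summing over $a$ and $h$, we have shown that
\[
V\le N^{o(1)}\Bigl(\frac1{nw}+N^{-\eta}V\Bigr)+\frac{C\Delta}{Kn}.
\]
We absorb the term involving $V$ into the left side, and obtain the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
By \eqref{e.sumrule}, the function $\mathsf g$ is nondecreasing and $\beta^2N$-Lipschitz, and $\mathsf h(1)\ge\mathsf g(1)\ge N\sP$. Let $\eps_*$ be the smallest $\eps\in[1/N,1]$ such that $\mathsf g(\eps)\ge N\sP-\Delta$.

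The function $\mathsf h$ is a minimum of uniformly Lipschitz functions of $\eps$. At almost every $\eps$, its derivative can therefore be computed with a minimizer held fixed. We have $\eps\,\partial_\eps\Pen\le\Pen$ and $(\phi_J')^2\le2\eps\phi_J$. By \eqref{e.opt} and \eqref{e.W}, the latter gives $\int(\gamma-Q)^2\le C\,\Pen/\eps$. Using \eqref{e.sumrule}, \eqref{e.pen} and Lemma~\ref{l.var}, we deduce that, for almost every $\eps\in[\eps_*,1]$,
\[
\mathsf h'(\eps)\le CN\Bigl(V+\frac{\Pen}{\eps}\Bigr)\le\frac{C\Delta}{K\eps}.
\]
By Lemma~\ref{l.min}, it follows that
\[
\mathsf g(\eps_*)\ge\mathsf h(\eps_*)-\frac{C\Delta}{K}\ge N\sP-\frac{C\Delta\log N}{K}>N\sP-\Delta.
\]
By continuity, we must have $\eps_*=1/N$. Hence $p_N(\theta)=\mathsf g(0)\ge N\sP-\Delta-\beta^2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t.main}]
If $F$ is a convex Lipschitz function of a standard Gaussian vector, then the map $\theta\mapsto\theta^{-1}\log\E[e^{\theta F}]$, extended by $\E[F]$ at zero, is convex \cite{chenconvex}. We apply this to $F=\log Z_N$. By Proposition~\ref{p.upper} and Lemma~\ref{l.theta},
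\[
\E\log Z_N\ge2p_N(\theta)-p_N(2\theta)\ge N\sP-4\Delta-CN^{1/5}.
\]
Since $\eta>0$ is arbitrary, we obtain that $N\sP-\E\log Z_N\le N^{1/5+o(1)}$.
\end{proof}

\section{Lower bound on the correction}\label{s.lower}

We again fix $\eta\in(0,1/100)$, but we now use the parameters
\[
\Delta:=N^{1/5-2\eta},\quad\theta:=(\Delta/N)^{1/5},\quad w:=N^{-1/5+\eta},\quad\lambda:=N^{-1/5-\eta},\quad\eps_0:=N^{-2/5}.
\]
Thus $N\eps_0\lambda^2=\Delta$ and $\lambda w^2=N^{-3/5+\eta}$.

\begin{proposition}\label{p.lower}
For every sufficiently large $N$, we have $p_N(\theta)\le N\sP-\Delta$.
\end{proposition}

\subsection{Random perturbations of the Parisi measure}
We choose a compact interval $S^+\subseteq(0,q_*)$ of positive length on which $\rho\ge c$, and let $S$ be its middle third. In the middle third of $S$, we place disjoint intervals $S_1,\dots,S_k$ of length $w$, with $k\ge c/w$. For a function $f$ supported in $[0,1]$, we write $f_j$ for its copy rescaled to $S_j$. We set
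\[
\zeta(s):=\sum_{i=0}^4(-1)^i\binom4i\Bigl(\frac{i+1}{6}-s\Bigr)_+.
\]
This is a nonzero Lipschitz function supported in $[1/6,5/6]$. We fix $\psi\in C_c^\infty((0,1))$ such that $\int\zeta\psi=1$. For $\xi\in[-1,1]^k$, we set $f_\xi:=\lambda\sum_j\xi_j\psi_j$. We denote by $\E_\xi$ the uniform average over $\xi$.

Write $\mu^\theta=\theta\delta_0+\rho\mathbf 1_S\,\d q+\nu_0$. For a Lipschitz function $f$ supported in $S$ with $|f'|\le\rho/2$, we define
\begin{equation}\label{e.Ghat}
\widehat G(\eps,f):=\min_{\nu'}\Bigl(G\bigl(\eps,\ \theta\delta_0+(\rho+f')\mathbf 1_S\,\d q+\nu'\bigr)+\frac{\beta^2n}{4}\mathcal W(\nu',\nu_0)\Bigr).
\end{equation}
Here $\nu'$ ranges over the measures on $[0,1]$ with the same mass as $\nu_0$, and $\mathcal W$ is the optimal transport cost for the squared distance. The function $\widehat G(\eps,\cdot)$ is convex, being a partial minimum of a jointly convex function.

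The minimization only serves to control $\Gamma'$ outside $S$. As in Lemma~\ref{l.min}, $\nu'$-almost every point minimizes $q\mapsto\int_q^1(\Gamma(q')-q')\,\d q'+(q-q_0)^2/2$ for some $q_0\in[0,1]$. Hence
\begin{equation}\label{e.kappa2}
\Gamma'\le2\qquad\nu'\text{-almost everywhere}.
\end{equation}
For each $(\eps,\xi)$, we select a minimizer in \eqref{e.Ghat} with $f=f_\xi$, in a measurable way. We denote by $\mu$ the measure appearing in the argument of $G$, and we use the notation of the previous sections for it. We also set
\[
b(q):=\Gamma(q)-q,\qquad
\mathcal V:=\int_\theta^1\EE\left[(R_u-Q(u))^2\right]\d u+\mathcal W(\nu',\nu_0).
\]

\begin{lemma}[Response of the overlap]\label{l.response}
Let $\eps\in[\eps_0,2\eps_0]$ and $\xi$ be such that $\mathcal V\prec\lambda^2$. For all but $o(k)$ indices $j$, we have
\begin{equation}\label{e.response}
t\int\zeta_j\,\rho\,b\,\d q=\lambda w\,(\xi_j+o(1)).
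\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Regularity.} Let $Q_*$ be the path of $\mu^\theta$. The perturbation $f_\xi$ moves mass by at most $C\lambda$, so
\[
\int(Q-Q_*)^2+\int(\gamma-Q_*)^2\prec\lambda^2.
\]
Set $y_0:=N^{-2/15}$, so that $\lambda^2=N^{-2\eta}y_0^3$ and $y_0^2\le\theta$. For $y\in[y_0,y_1]$, the levels at which $Q_*\in[2y,3y]$ have measure at least $cy$. By Markov's inequality, most of them satisfy $|Q-Q_*|+|\gamma-Q_*|\le y$. Hence $\nu([y,4y])\ge cy$ and $\Gamma(y)\le4y$.

Fix a compact interval $\mathcal U$ that lies in the interior of $x_*(S^+)$ and contains $x_*(S)$ in its own interior. For $N$ large, we have $Q^{-1}(S)\subseteq\mathcal U$. By \eqref{e.kappa2}, we thus have $\kappa\le2$ almost everywhere outside $\mathcal U$. Moreover, for every interval $J$ of levels,
\begin{equation}\label{e.kappaJ}
\int_J\kappa\le2|J|+C\osc_J\gamma.
\end{equation}
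This proves regularity above $y_0$.

\smallskip
\emph{Step 2. Third moments.} Let $\mathcal M$ be the Hardy--Littlewood maximal function of $\gamma-Q_*$, so that $\int\mathcal M^2\prec\lambda^2$. The path $Q_*$ is Lipschitz near $\mathcal U$. For $u\in\mathcal U$ and $\mathcal M(u)\le h\le c$, monotonicity gives
\[
\gamma(u+h)-\gamma(u-h)\le\frac1h\int_{u+h}^{u+2h}\gamma-\frac1h\int_{u-2h}^{u-h}\gamma\le Ch.
\]
By \eqref{e.sandwich} and \eqref{e.kappaJ}, the event $\{|\bar r_u|>2Ch\}$ then has probability at most $C/(nh^3)$. Together with \eqref{e.omega}, this yields
\[
m(u)^3\prec\mathcal M(u)^3+\frac{1+\kappa(u)}{n}\qquad\text{for }u\in\mathcal U.
\]
Using Lemma~\ref{l.third} outside $\mathcal U$, and the bound $\lambda\le Cn^{-1/3}$, we obtain that $\int_\theta^1m^2\prec n^{-2/3}$.

We call $u\in\mathcal U$ \emph{good} if \eqref{e.cavity} holds at $u$ and
\[
|\gamma(u)-Q(u)|+\mathcal M(u)\le N^{-1/5},\qquad\kappa(u)+ne_0(u)\le N^{\eta/2},\qquad|\Theta(u)|\le N^{-1/5}.
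\]
To see that the last condition usually holds, note that $\sa_{\mu_*}(Q_*(u))=u\,\sfb_{\mu_*}(Q_*(u))$ on $\mathcal U$, by \eqref{e.Xi}. By Duhamel's formula for the differentiated Parisi equation and Gronwall's lemma, the functions $\sa_\mu$ and $\sfb_\mu$ are Lipschitz with respect to $x_\mu\in L^1$. Also, $\|\tilde x-x_*\|_{L^1}\prec\lambda+\theta^2\prec\lambda$. Thus $|\Theta|\prec\lambda+|\tQ-Q_*|$ on $\mathcal U$.

By Markov's inequality, the levels of $\mathcal U$ that are not good therefore have measure $\prec N^{-\eta/2}$. At a good level, we have $m(u)^3\prec N^{\eta/2}/n$ and $v(u)\le m(u)^2$. Proposition~\ref{p.cavity} then gives
\begin{equation}\label{e.flat}
|\Xi(\tQ(u))+\Lambda(u)|\prec\frac{N^{\eta/2}}{n}\le N^{-\eta/2}\lambda w^2.
\end{equation}

\smallskip
\emph{Step 3. Choice of the indices.} The intervals $S_j$ are at distance at least $c$ from the support of $\nu_0$, so $\sum_j\nu'(S_j)\le C\mathcal V$. By Markov's inequality, all but $o(k)$ indices $j$ satisfy
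\begin{equation}\label{e.goodj}
\int_{S_j}b^2\,\d\mu+\nu'(S_j)+\osc_{Q^{-1}(S_j)}\Lambda\prec\lambda^2w,
\end{equation}
and are such that the levels in $Q^{-1}(S_j)$ that are not good have measure $\prec N^{-\eta/2}w$. We fix such an index.

Let $S_j'$ be obtained by removing a length $w/10$ at each end of $S_j$. Since $\Gamma$ is nondecreasing and $\lambda=N^{-2\eta}w$, the bound \eqref{e.goodj} implies that $b=o(w)$ at every point of $S_j$ at distance at least $w/20$ from its ends. The measure $\tilde\mu$ is the image of $\mu$ under the increasing map $q\mapsto q+tb(q)$. Hence the segment between $q$ and its image can meet $S_j'$ only if $q\in S_j$. It follows that $\tilde\mu(S_j')\le Cw$, and that
\[
\int_{S_j'}|\tilde x-x|\le\int_{S_j}|b|\,\d\mu\prec\lambda w.
\]
By applying Taylor's formula to a primitive of $\zeta_j$, we also get
\begin{equation}\label{e.transport}
\int\zeta_j(\tilde x-x)=-t\int\zeta_jb\,\d\mu+O\Bigl(\frac1w\int_{S_j}b^2\,\d\mu\Bigr)=-t\int\zeta_j\rho\,b\,\d q+o(\lambda w).
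\end{equation}
In the last step, we used \eqref{e.goodj} and the bound $|f_\xi'|\le C\lambda/w$. Finally, there is a constant $c_j$ such that, on $S_j$,
\begin{equation}\label{e.xloc}
x-x_*-c_j=\lambda\xi_j\psi_j+O(\nu'(S_j)).
\end{equation}

\smallskip
\emph{Step 4. A fourth difference.} Let $F$ solve $F''=\tilde x-x_*-c_j$ on $S_j'$, with $F=F'=0$ at the left end. Then $|F'|\prec\lambda w$ and $|F|\prec\lambda w^2$. Since $\tilde x$ varies by $O(w)$ on $S_j'$, the functions $\sa$ and $\sfb$ are affine there up to an error $O(w^2)$, and so is $x_*$. By \eqref{e.Xi}, there are thus a cubic polynomial $P$ and a constant $\sfb_0\ge c$ such that
\[
\Xi=P-\sfb_0F+O(w^4)\qquad\text{on }S_j'.
\]
Let $q_0<\dots<q_4$ be the points that cut $S_j$ into six equal parts. Since $\mu\ge c\,\d q$ on $S_j$, we can find good levels $u_0,\dots,u_4\in Q^{-1}(S_j)$ such that $|\tQ(u_i)-q_i|\le N^{-\eta/3}w$. By \eqref{e.flat} and \eqref{e.goodj}, the five numbers $\Xi(\tQ(u_i))$ agree up to $o(\lambda w^2)$.

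We take the fourth divided difference at the points $\tQ(u_i)$, which annihilates $P$. By our bounds on $F$ and $F'$, we can then move these points to $q_0,\dots,q_4$. We obtain that
\[
w\int\zeta_jF''=\sum_{i=0}^4(-1)^i\binom4iF(q_i)=o(\lambda w^2).
\]
Combining this with \eqref{e.transport} and \eqref{e.xloc} yields \eqref{e.response}.
\end{proof}

\subsection{Response implies fluctuations}

\begin{proof}[Proof of Proposition~\ref{p.lower}]
Suppose that $p_N(\theta)>N\sP-\Delta$ for infinitely many $N$. We work along this subsequence.

\smallskip
\emph{Step 1.} We show that there exists $\eps\in[\eps_0,2\eps_0]$ such that
\begin{equation}\label{e.Vsmall}
\E_\xi[\mathcal V]\prec\lambda^2.
\end{equation}
Let $G_\xi$ be the value of $G(2\eps_0,\cdot)$ at the measure $\mu^\theta+f_\xi'\,\d q$. For this measure, \eqref{e.second} and \eqref{e.BLr} give
\[
0\le\partial_{\xi_j}^2G_\xi\prec\Delta\Bigl(w+\int_{S_j}\Gamma'\Bigr).
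\]
By convexity and an integration by parts in each $\xi_j$, we get
\[
\E_\xi[G_\xi]-G_0\le\sum_j\E_\xi[\xi_j\partial_{\xi_j}G_\xi]=\sum_j\E_\xi\Bigl[\frac{1-\xi_j^2}{2}\partial_{\xi_j}^2G_\xi\Bigr]\prec\Delta.
\]
By Lemma~\ref{l.theta}, we have $G_0\le N\sP+C\Delta$. Moreover, $\widehat G(2\eps_0,f_\xi)\le G_\xi$, while $\widehat G(\eps_0,f_\xi)\ge p_N(\theta)>N\sP-\Delta$. By \eqref{e.sumrule}, we have $\partial_\eps\widehat G(\eps,f_\xi)=\beta^2N\mathcal V/4$ for almost every $\eps$. Therefore
\[
N\int_{\eps_0}^{2\eps_0}\E_\xi[\mathcal V]\,\d\eps\prec\Delta,
\]
which gives \eqref{e.Vsmall}.

\smallskip
\emph{Step 2.} We fix this $\eps$, and set $V_j:=\int_{S_j}\Var(r_q)\,\d q$, so that $\sum_jV_j\le C\mathcal V$. By \eqref{e.Vsmall}, Markov's inequality and Lemma~\ref{l.response}, the relation \eqref{e.response} holds for a proportion $1-o(1)$ of the pairs $(j,\xi)$. We can therefore fix an index $j$ and the coordinates $(\xi_i)_{i\ne j}$ in such a way that
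\begin{equation}\label{e.line}
\int_{-1}^1V_j\,\d\xi_j\prec\lambda^2w,
\end{equation}
and that \eqref{e.response} holds for some $\xi_j^-\le-1/2$ and some $\xi_j^+\ge1/2$.

For $s$ near zero, consider the convex function of two variables
\[
\mathcal G(\xi_j,s):=\widehat G(\eps,f_\xi+s\lambda\rho\,\zeta_j).
\]
At each point $(\xi_j,0)$, freezing the minimizer $\nu'$ gives a smooth function that touches $\mathcal G$ from above. Hence $\mathcal G$ is differentiable at this point. By \eqref{e.first} and \eqref{e.response},
\begin{equation}\label{e.jump}
\partial_s\mathcal G(\xi_j^+,0)-\partial_s\mathcal G(\xi_j^-,0)\ge c\,n\lambda^2w\ge c\,\Delta w.
\end{equation}

On the other hand, if $f$ is supported in $S_j$ and bounded by $C\lambda$, then $s_f^2\le Cn^2\lambda^2wV_j$. By \eqref{e.second}, the Hessian of the touching function at $(\xi_j,0)$ thus has norm at most
\[
\mathsf L(\xi_j):=C\Delta w\Bigl(nV_j+\sqrt{nV_j}\Bigr).
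\]
If a convex function is touched from above at a point $z$ by a function whose Hessian has norm $\mathsf L$, then its subgradients at $z+h$ are within $(C\mathsf L+o(1))|h|$ of its gradient at $z$. Since $\mathsf L$ is bounded for fixed $N$, the function $\partial_s\mathcal G(\cdot,0)$ is Lipschitz, and its derivative is at most $C\mathsf L(\xi_j)$. By \eqref{e.line}, the left side of \eqref{e.jump} is therefore
\[
\prec\Delta w\bigl(\Delta w+\sqrt{\Delta w}\bigr).
\]
As $\Delta w=N^{-\eta}$, this contradicts \eqref{e.jump}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.main}, and of Theorem~\ref{t.typical}]
By Jensen's inequality and Proposition~\ref{p.lower}, we have $\E\log Z_N\le p_N(\theta)\le N\sP-N^{1/5-2\eta}$. Since $\eta$ is arbitrary, the proof of Theorem~\ref{t.main} is complete.

By Markov's inequality, Proposition~\ref{p.lower} also gives
\[
\P\left[\log Z_N\ge N\sP-\Delta/2\right]\le e^{-\theta\Delta/2},
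\qquad\text{where }\theta\Delta=N^{1/25-12\eta/5}.
\]
This proves the last statement of Theorem~\ref{t.typical}, as well as the lower bound on $N\sP-\log Z_N$. Finally, we have $\E[(\log Z_N-N\sP)_+]\le\theta^{-1}\E[e^{\theta(\log Z_N-N\sP)}]\le\theta^{-1}$. By Theorem~\ref{t.main}, it follows that $\E[(N\sP-\log Z_N)_+]\le N^{1/5+o(1)}$, and Markov's inequality gives the remaining bound.
\end{proof}

\end{document}
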